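\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title{The Entropy of the K--Satisfiability Problem is Singular at the Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of solutions of random K--SAT is studied just below the
satisfiability threshold $\alpha_c$. For every $K\ge3$ we prove that the
entropy reaches its positive terminal value with a vertical tangent: the
entropy lost per added clause is at least $c/\sqrt{\alpha_c-\alpha}$. The
exponent is the one expected from one--step replica symmetry breaking, which
is not assumed. For $K=2$ the slope stays bounded.
\end{abstract}
\maketitle

Random Boolean formulas are a standard model of phase transitions in
combinatorial problems. An instance of random K--SAT on $N$ variables
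consists of $\alpha N$ independent clauses, each the disjunction of $K$
distinct random variables with random signs. Its number $\NN$ of solutions
drops to zero when $\alpha$ crosses a threshold $\alpha_c$. Monasson and
Zecchina \cite{MZ} computed the entropy $S(\alpha)=\lim N^{-1}\ln\NN$ in the
replica symmetric (RS) theory, as a power series in $\alpha$. They found it
still positive at $\alpha_c$, and suggested that the RS expression might hold
up to that point. Positivity has since become a theorem \cite{BD}. The way in
which $S$ approaches its terminal value is a finer question.

For $K=2$, where $\alpha_c=1$, the RS expression has been proved in the whole
satisfiable phase \cite{twosat}.

For $K\ge3$ the threshold itself is now understood. It was determined for
large $K$ by Ding, Sly and Sun \cite{DSS}, shown to exist for all $K$ by
Carenini \cite{Car} and again in \cite{OAI}, and determined for all $K$ by
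Achlioptas and Vorobyev \cite{AV}. Results on the entropy stop short of it.
The RS expression is proved at low density \cite{low}. For large $K$, the
condensation threshold has been located and solutions can be counted below it
\cite{cond}. The M\'ezard--Parisi formula \cite{Pan} gives the free energy as
an infimum over hierarchies of arbitrary depth, from which, to our knowledge,
the critical behaviour of $S$ has not been extracted. The closest earlier work
is the one--step replica symmetry breaking picture \cite{cavity}. There the
logarithm of the number of clusters has a quadratic maximum as a function of
their internal entropy, so that $S$ should have a square--root singularity at
$\alpha_c$. This is a heuristic argument for K--SAT; the one--step entropy was
proved in \cite{SSZ} for another model, regular NAE--SAT at large $K$.

In this letter we prove that the singularity is present, and at least as
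strong as predicted, for every $K\ge3$ including $K=3$. The main result is as
follows.

{\em Let $K\ge3$. For every $0<\alpha<\alpha_c$, $N^{-1}\ln\NN$ converges in
probability to a constant $S(\alpha)$, which is a concave function of
$\alpha^{-1/(K-1)}$. Let $S(\alpha_c)>0$ denote its left limit at the
threshold. There is $c=c(K)>0$ such that
\begin{equation}
S(\alpha)-S(\alpha')\ \ge\ c\left(\sqrt{\alpha_c-\alpha}
-\sqrt{\alpha_c-\alpha'}\right),\qquad 0<\alpha<\alpha'\le\alpha_c .
\label{main}
\end{equation}
In particular $S(\alpha)\ge S(\alpha_c)+c\sqrt{\alpha_c-\alpha}$. For $K=2$,
on the contrary, $S(\alpha)-S(\alpha')\le5(\alpha'-\alpha)$ whenever
$1/2\le\alpha<\alpha'<1$.}

We use three known facts about $K\ge3$. First, the probability of
satisfiability tends to zero above $\alpha_c$ and is $1-O(N^{2/K-1})$ at any
fixed density below it \cite{OAI}. Second, $N^{-1}\ln\NN$ converges in
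probability to a constant, outside a countable set of exceptional densities,
in the range where the probability of unsatisfiability is
$O((\ln N)^{-1-\eta})$ for some $\eta>0$ \cite{AM}. By the first fact this
range is $\alpha<\alpha_c$. Third, $3<\alpha_c\le2^K\ln2$, and
$\alpha_c<4.5$ for $K=3$ \cite{bounds}. The positivity of $S(\alpha_c)$
already follows from the presence of about $e^{-K\alpha}N$ unused variables.
We write $p=K/(K-1)$ and $(a)_K=a(a-1)\cdots(a-K+1)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% Concavity
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
Concavity comes from the interpolation of \cite{interp,AM}, run between blocks
of unequal densities. Let $S$ be the nonincreasing left--continuous version of
the limit, and count its jumps as exceptional. By monotonicity the number of
clauses may be taken to be Poisson. Choose nonexceptional
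$\alpha_1,\alpha_2<\alpha_c$, positive weights with $w_1+w_2=1$, and a
nonexceptional $\alpha<\bar\alpha$, where
$\bar\alpha^{-1/(K-1)}=\sum_iw_i\alpha_i^{-1/(K-1)}$. Split the variables into
blocks of sizes $N_i=w_iN+O(1)$. At stage $s\in[0,1]$ draw on average
$s\alpha N$ clauses on all variables and $(1-s)\alpha_iN_i$ clauses inside
block $i$.

Put $\phi=1-e^{-\NN/z}$. A clause violated by a fraction $X$ of the solutions
lowers $\phi$ by $\sum_{k\ge1}\pi_kX^k$, where $\pi_k$ are the Poisson weights
of mean $\NN/z$. Hence
\begin{equation}
\frac{d}{ds}\E\phi=2^{-K}\,\E\sum_{k\ge1}\pi_k\left\langle
\sum_i\alpha_iN_i\frac{(a_i)_K}{(N_i)_K}-\alpha N\frac{(a_1+a_2)_K}{(N)_K}
\right\rangle ,
\end{equation}
where the bracket averages over $k$ independent uniform solutions and $a_i$
counts the variables of block $i$ on which they all agree. H\"older's
inequality gives
$\sum_i\alpha_iN_i(a_i/N_i)^K\ge(\bar\alpha-o(1))N((a_1+a_2)/N)^K$. Also
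$(a)_K/(N)_K\le(a/N)^K$, and $(a)_K\ge(1-\eta)a^K-O_\eta(1)$ for any $\eta>0$.
The derivative is therefore at least $-o(1)$. For
$\ln z=N(\sum_iw_iS(\alpha_i)-\eta)$ we have $\E\phi\to1$ at $s=0$, hence at
$s=1$. It follows that $S(\alpha)\ge\sum_iw_iS(\alpha_i)$, and left continuity
gives the stated concavity. Thus $S$ is continuous, and by monotonicity there
are no exceptional densities. In terms of the right derivative,
\begin{equation}
\alpha^p\,|S'(\alpha)|\quad\hbox{is nondecreasing on }(0,\alpha_c).
\label{mono}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% K=2
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
The case $K=2$ is quickly settled. For a positive random variable $a$, let
$a'$ be an independent copy, let $U,U'$ be independent sums of
Poisson$(\alpha)$ further copies, and put
\begin{equation}
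\mathcal B(\alpha,a)=\E\ln(e^{-U}+e^{-U'})-\alpha\,\E\ln(1-e^{-a-a'}).
\end{equation}
By \cite{twosat}, $S(\alpha')=\mathcal B(\alpha',a)$ for an integrable $a$
which, at density $\alpha'$, has the law of $U+\ln(e^{-U}+e^{-U'})$. Then
$e^{-a}$ is symmetric about $1/2$, and the RS upper bound of \cite{interp}
gives $S(\alpha)\le\mathcal B(\alpha,a)$. Taking means in the fixed point
equation yields $\E\min(U,U')\le\ln2-(1-\alpha')\E a\le\ln2$. Hence
$\E\min(a,U')\le\ln2/(1-e^{-\alpha'})$ at density $\alpha'$, and a fortiori at
smaller densities. One more term $a$ in $U$ lowers $\ln(e^{-U}+e^{-U'})$ by at
most $\min(a,U')+\ln2$, while the second term of $\mathcal B$ increases with
$\alpha$. Therefore
$S(\alpha)-S(\alpha')\le2\ln2\,[1+(1-e^{-\alpha'})^{-1}](\alpha'-\alpha)$,
which is at most $5(\alpha'-\alpha)$ for $\alpha'\ge1/2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
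% K >= 3 : the partition function
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
From now on $K\ge3$. A clause in which $K-1$ variables occur nowhere else acts
as a random field on its remaining variable: it affects the entropy but not
satisfiability. We shall show that near $\alpha_c$ a bounded number of extra
constraints can reverse a positive fraction of the variables carrying such
fields. A partial annealing \cite{anneal} of the fields turns this into a
differential inequality. Integrating it along a path in parameter space, in
the manner of Aizenman and Grimmett \cite{AG}, will give (\ref{main}).

Let $n\to\infty$, let $\gamma>0$ be a small constant with $(1+\gamma)^K\le2$,
and let $n\le N\le n'=\lceil(1+\gamma)n\rceil$. Each ordered clause on the
variables $x_1,x_2,\dots$ arrives as a Poisson process of rate
$2^{-K}/(n)_K$ during the time interval $[0,\alpha_cn]$. Each arrival carries
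an independent uniform mark in $[0,1]$. The arrivals on the first $N$
variables form $\omega=\omega_N$, with total rate $(N)_K/(n)_K\ge1$. Those
before time $n$ are {\em early}, the others {\em late}.

A {\em constraint} $\Gamma$ is a conjunction of additional clauses of any
lengths, with $|\Gamma|$ literals in all. The lifetime $T(\sigma)$ of an
assignment is $n$ if $\sigma$ violates $\Gamma$ or an early clause. Otherwise
it is the arrival time of the first clause that $\sigma$ violates, or
$\alpha_cn$ if there is none. Let $T_{\max}$ be the largest lifetime for
$\Gamma=\emptyset$. If $N/n\to\nu$, the density at time $\theta n$ tends to
$\theta\nu^{K-1}$, so that
\begin{equation}
T_{\max}/n\to\alpha_c\nu^{1-K}\quad\hbox{in probability.}
\label{tmax}
\end{equation}

An early clause is {\em pendant} if its last $K-1$ variables occur nowhere
else in $\omega$ or $\Gamma$. Let $J=J(\omega,\Gamma)$ be the set of pendant
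clauses with mark at most $\epsilon$. For $\xi\in\{\pm1\}^J$, give the first
literal of each $j\in J$ the sign $\xi_j$; this does not alter $T_{\max}$.
For $0<t\le\lambda\le1/2$ and $y=\lambda/t$ define
\begin{equation}
Z(\xi)=\sum_\sigma e^{T(\sigma)/t},\qquad
V(\omega,\Gamma)=\frac1y\ln\Big(2^{-|J|}\sum_\xi Z(\xi)^\lambda\Big),\qquad
P_\Gamma(\xi)=\frac{Z(\xi)^\lambda}{\sum_{\xi'}Z(\xi')^\lambda}.
\end{equation}
The {\em cost} of a further constraint $A$ is
$u_\Gamma(A)=V(\omega,\Gamma)-V(\omega,\Gamma\wedge A)$. Below, $c>0$ and the
constants in $O(\cdot)$ depend on $K$ only, and $c$ may change from line to
line. Terms $o(1)$ refer to $n\to\infty$.

Deleting a clause which contains a variable found nowhere else multiplies $Z$
by a factor in $[1,2]$. Keeping one sign $\xi_j$ at its original value,
instead of averaging over it, thus changes $V$ by at most $t\ln2$. Two systems
that differ by a bounded number of clauses of length at most $K$ may therefore
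be compared with a common set $J$, at the price of an error $O(t)$. We do so
without further comment. For a clause $A=\ell_1\vee\dots\vee\ell_k$ with
$k\le K$, the sum $Z$ under $\Gamma\wedge A$ lies between the largest and the
total of the sums under $\Gamma\wedge\ell_i$. As $\lambda\le1$,
\begin{equation}
-O(t)\le u_\Gamma(A)\le\alpha_cn+O(t),\qquad
u_\Gamma(A)=\min_iu_\Gamma(\ell_i)+O(\zeta),\qquad\zeta=t+1/y .
\label{trop}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% The cost of a clause
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
We first bound the cost of a clause. {\em For any fixed $\Gamma$ and
independent uniform $K$--clauses $C,C'$,}
\begin{equation}
\E\,u_\Gamma(C)\le1+O(t),\qquad
\E\big[\min(u_\Gamma(C),u_\Gamma(C'))_+^2\big]=O(1).
\label{clause}
\end{equation}
Let $\pi_e(\omega)$ be the derivative of $V$ with respect to the time
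$\theta_e$ of a late arrival $e$. It is the probability that
$T(\sigma)=\theta_e$ when $\xi$ is drawn from $P_\Gamma$ and $\sigma$ with
weight $e^{T(\sigma)/t}$. Hence $\pi_e\ge0$ and $\sum_e\pi_e\le1$. Mecke's
formula \cite{LP} gives $\E\int\pi_e(\omega+e)\,d\theta\le1$ for an inserted
arrival $e=(C,\theta)$. As $\theta$ goes from $n$ to $\alpha_cn$,
$V(\omega+e,\Gamma)$ increases from $V(\omega,\Gamma\wedge C)$ to
$V(\omega,\Gamma)+O(t)$. This proves the first bound.

Similarly $\sum_e\pi_e(\omega)\sum_{e'}\pi_{e'}(\omega-e)\le1$. With
$e'=(C',\theta')$ this gives
$\E\iint\pi_e(\omega+e+e')\,\pi_{e'}(\omega+e')\,d\theta\,d\theta'\le1$.
The integral of the first factor over $\theta$ is at least
$[V(\omega+e',\Gamma)-V(\omega,\Gamma\wedge C)-O(t)]_+$. Taking
$V(\omega+e',\Gamma)$ as the remaining integration variable, the double
integral is at least $\frac12[\min(u_\Gamma(C),u_\Gamma(C'))-O(t)]_+^2$. This
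proves the second bound.

Next we compare short clauses with full ones, an idea that goes back to
Friedgut \cite{Fri} and is central in \cite{Car,OAI}. Let $q_\Gamma(w)$ be the
fraction of $(K-1)$--clauses whose cost exceeds $w$. Given a set containing a
fraction $\beta$ of all literals, the fraction of $k$--clauses built from it
has $k$-th root $\beta+O(1/N)$. By (\ref{trop}),
\[
q_\Gamma(w)^{1/(K-1)}\le
\Prob_C\big(u_\Gamma(C)>w-O(\zeta)\big)^{1/K}+O(1/N).
\]
Since $q_\Gamma(w)=0$ for $w>\alpha_cn+O(1)$, the second bound in
(\ref{clause}) gives $\E q_\Gamma(w)^{2p}=O(w^{-2})$. Now $2/p\ge4/3$ because
$K\ge3$. Using also the first bound, we obtain for fixed $R$
\begin{equation}
\E\int_0^Rq_\Gamma(w)^p\,dw\le1+O(\zeta)+o(1),\qquad
\E\,q_\Gamma(w)^2=O(w^{-4/3}).
\label{q}
\end{equation}
Finally, let $A_1,\dots,A_k$ be independent uniform $(K-1)$--clauses and
$\Gamma_i=\Gamma\wedge A_1\wedge\dots\wedge A_{i-1}$. The cost of their
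conjunction is $\sum_iu_{\Gamma_i}(A_i)$, and it exceeds $w$ only if some term
exceeds $w/k$. As (\ref{q}) is uniform in $\Gamma$, Jensen's and Minkowski's
inequalities give
\begin{equation}
\E\Big[\Prob\big(u_\Gamma(A_1\wedge\dots\wedge A_k)>w\mid\omega\big)^2\Big]
=O(k^4w^{-4/3}).
\label{tail}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% The cost of a variable
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
The cost of a variable is bounded from below by a cavity argument \cite{ASS}.
From here on $N$ is uniform in $\{n,\dots,n'-1\}$, and $\Gamma$ consists of a
Poisson number, of fixed mean $m$, of independent uniform $(K-1)$--clauses.
For the moment these use the first $n$ variables only.

Split the clauses of $\omega_{N+1}$ containing $x_{N+1}$ according to its
sign, and erase that variable. This leaves two independent Poisson lists of
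uniform $(K-1)$--clauses, each of mean length
$d=\frac12K\alpha_c(1+O(\gamma))$. Let $U,U'$ be the costs $u_\Gamma$ of
their conjunctions in $\omega_N$. Either value of $x_{N+1}$ disposes of one
list, and imposing the other as a constraint can only shorten lifetimes. Thus
\[
\E[V(\omega_N,\Gamma)-V(\omega_{N+1},\Gamma)]\le\E\min(U,U')+O(t).
\]
The left side telescopes over $N$. By (\ref{tail}) the cost of $\Gamma$ is
bounded in probability, and it is at most $\alpha_cn+O(|\Gamma|)$, so its mean
is $o(n)$. Then (\ref{tmax}) gives
$\E V(\omega_n,\Gamma)\ge\alpha_cn-o(n)$ and
$\E V(\omega_{n'},\Gamma)\le\alpha_c(1+\gamma)^{1-K}n+tn'\ln2+o(n)$. Moreover
$U$ and $U'$ are independent given $N,\omega,\Gamma$, so (\ref{tail}) implies
$\Prob(\min(U,U')>w)=O(w^{-4/3})$, which is integrable at infinity. Denoting
truncation to $[0,R]$ by a bar, we find
\begin{equation}
\E\min(\bar U,\bar U')\ge(K-1)\alpha_c-O(\gamma+t/\gamma+R^{-1/3})-o(1).
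\label{site}
\end{equation}
With probability $1-o(1)$ no variable is repeated in $\Gamma$. By permutation
symmetry, (\ref{site}) therefore also holds when $\Gamma$ is drawn on all $N$
variables, as we assume hereafter.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% A voting rule
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
For an upper bound we choose the value of $x_{N+1}$ by a vote. Take two
independent Poisson processes of rate one on $(0,\infty)$, and give a point at
$z$ the weight $[\ln(r/z)]_+$. Here $r=1.69$ for $K=3$ and $r=K\ln2$ for
$K\ge4$, so that $r\ge K\alpha_c2^{-K}$. The process with the smaller total
weight loses, ties being broken by a fair coin. Let $L(z)$ be the mean number
of points of the loser in $(0,z]$. {\em There is $c_*=c_*(K)>0$ such that}
\begin{equation}
L(z)\le(1-c_*)\,\frac rp\left(\frac zr\right)^p\qquad\hbox{for all }z>0 .
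\label{vote}
\end{equation}
This is a quantitative counterpart of the observation \cite{MZ} that the RS
ground state energy overestimates the threshold.

To prove it, let first $z=re^{-a}$ with $a\ge0$. The total weights $W,W'$ are
sums of Poisson$(r)$ unit exponentials. A uniform point of $(0,z]$ has weight
$a+E$, with $E$ a unit exponential. Mecke's formula gives
$L(z)=2z\,\Prob(W'>W+E+a)$. View $W'$ as the $Y$-th point of a Poisson process
of rate one, where $Y$ is Poisson$(r)$, and let $G$ count the points of this
process in $[0,W+E]$. Then
\begin{equation}
\frac{L(z)}z=e^{-a}\sum_{i\ge0}b_i\frac{a^i}{i!},\qquad
b_i=2\,\Prob(Y-G>i)=2\sum_{h>i}e^{-2r}\frac{(2r)^h}{h!}\,
\Prob\big({\rm Bin}(2h-i,\tfrac12)>h\big).
\label{bi}
\end{equation}
For the last form, suppose $W$ has $l$ terms and put $h=Y+l$. The event
$G<Y-i$ means at least $l+1$ successes in $h-i$ fair trials, and $Y$ is
${\rm Bin}(h,\frac12)$ given $h$. Writing
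$4^{-h}\binom{2h}h=\pi^{-1}\int_0^\pi\cos^{2h}\varphi\,d\varphi$, one finds
\[
b_0=1-\iota,\qquad b_1=1-2\iota+e^{-2r},\qquad \iota=e^{-r}I_0(r),
\]
where $I_0$ is the modified Bessel function.

The sequence $b_i$ is log--concave. Indeed $W+E$ has density
$e^{-r-x}I_0(2\sqrt{rx})$, which is log--concave because $I_0(2\sqrt x)$ is a
product of factors $1+x/x_k$ with $x_k>0$. For log--concave $f$ the numbers
$\int_0^\infty x^kf(x)\,dx/k!$ are log--concave in $k$ \cite{KPB}, so the law
of $G$ is log--concave. Convolutions and tail sums preserve this property.

For $K\ge4$ we have $K\iota\ge1+(K-1)e^{-2r}$. If $K=4$, this reads
$I_0(4\ln2)\ge4+3/64$, and the first five terms of the Bessel series already
exceed $4.06$. If $K\ge5$, then
$\iota\ge\pi^{-1}\int_0^\pi e^{-r\varphi^2/2}d\varphi\ge0.99/\sqrt{2\pi r}$
gives $K\iota>1.05$, which suffices. The inequality implies $b_0<1/p$ and
$b_1/b_0\le(K-2)/(K-1)$. As $b_i\le b_0(b_1/b_0)^i$, we get
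$L(z)/z\le b_0e^{-a/(K-1)}$, which is (\ref{vote}) for $z\le r$.

For $K=3$ the series (\ref{bi}) give, to five decimals, $b_0=0.65826$,
$b_1=0.35057$ and $b_2=0.15134$. By log--concavity,
$b_i\le b_2\,(0.432)^{i-2}\le0.6666\cdot2^{-i}$ for $i\ge2$. Consequently
\[
10^4\Big(0.6666\,e^{a/2}-\sum_ib_i\frac{a^i}{i!}\Big)
\ge83-173a+76a^2+29a^3\ge4.6+4.2\,a>0 ,
\]
where the convex cubic has been bounded using its tangent at $a=0.8$. Since
$0.6666<2/3=1/p$, this is again (\ref{vote}) for $z\le r$.

For $z>r$ and any $K\ge3$, convexity gives
$L(z)=L(r)+z-r<r/p+z-r\le(r/p)(z/r)^p$. The ratio of the two extreme terms is
continuous on $[r,\infty)$ and vanishes at infinity, so its supremum is less
than one. This completes the proof of (\ref{vote}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% Reversal of costs
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
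\medskip
The margin $c_*$ forces the ordering of costs to depend on $\Gamma$. Let
$\Gamma'$ be an independent copy of $\Gamma$, and let $A,B$ be independent
uniform $(K-1)$--clauses. {\em There are positive constants
$\gamma,m,g,R',y_0,t_0$, depending only on $K$, such that for $y\ge y_0$,
$t\le t_0$, all $\epsilon$ and large $n$, with probability at least $g$,}
\begin{equation}
\begin{gathered}
u_\Gamma(A)\ge u_\Gamma(B)+g,\qquad u_{\Gamma'}(B)\ge u_{\Gamma'}(A)+g,\\
\max\big(|\Gamma|,\ |\Gamma'|,\ u_\emptyset(\Gamma\wedge A),\
u_\emptyset(\Gamma'\wedge A)\big)\le R'.
\end{gathered}
\label{flip}
\end{equation}

Given $N$ and $\omega$, put $v(A)=\E_\Gamma\bar u_\Gamma(A)$. Arrange the
$(K-1)$--clauses as $A(\rho)$, $\rho\in[0,1]$, each on an interval of the same
length, so that $v(A(\rho))$ is nonincreasing. Generate the two lists at
$x_{N+1}$ from the two processes of the vote, a point $z\le d$ producing the
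clause $A(z/d)$, and put each list in random order. The outcome of the vote
does not involve $\Gamma$. Moreover $\min(\bar U,\bar U')$ is at most the sum
of $\bar u_{\Gamma_i}(A_i)$ over the losing list.

We may replace $\Gamma_i$ by $\Gamma$ in this sum. For any function $F$ with
$|F|\le R$, let $\chi(A)$ be the sign of
$\E_\Gamma[F(\Gamma\wedge A)-F(\Gamma)]$. Mecke's formula and the
Cauchy--Schwarz inequality give
\[
\E_A\big|\E_\Gamma[F(\Gamma\wedge A)-F(\Gamma)]\big|
=\E_\Gamma\Big[F(\Gamma)\Big(\frac1m\sum_{A\in\Gamma}\chi(A)-\E_A\chi\Big)\Big]
\le\frac R{\sqrt m}.
\]
Applied $i-1$ times, this shows that
$\E|\E_\Gamma\bar u_{\Gamma_i}(A_i)-v(A_i)|\le(i-1)R/\sqrt m$. Summed over
both lists, the error is $O(R/\sqrt m)$.

Let $\rho(w)$ be the length of the initial interval on which $v(A(\rho))>w$.
The mean total of $v$ over the losing list is $\int_0^RL(d\cdot\rho(w))\,dw$.
Since $r\ge K\alpha_c2^{-K}$, we have
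$(r/p)(d/r)^p\le(1+O(\gamma))(K-1)\alpha_c$. Hence (\ref{vote}) gives
\begin{equation}
\E\min(\bar U,\bar U')\le(1-c_*+O(\gamma))(K-1)\alpha_c\;
\E\int_0^1\bar u_\Gamma(A(\rho))\,p\rho^{p-1}d\rho+O(R/\sqrt m).
\label{upper}
\end{equation}
Define $X=\bar u_\Gamma(A(\rho'))-\bar u_\Gamma(A(\rho))$ and
$\mathcal I=\iint_{\rho<\rho'}X_+\,d\rho\,d\rho'$. For $0<w<R$ the set
$\{\rho:\bar u_\Gamma(A(\rho))>w\}$ has measure $q=q_\Gamma(w)$. Let $e(w)$ be
the measure of its part outside $[0,q]$, which is also the measure of the part
of $[0,q]$ that it misses. Pairs taken from these two parts are inverted, so
$\mathcal I\ge\int_0^Re(w)^2dw$. The integral in (\ref{upper}) is therefore at
most $\int_0^R(q^p+p\,e)\,dw\le\int_0^Rq^p\,dw+2\sqrt{R\,\mathcal I}$.
Combining (\ref{q}), (\ref{site}) and (\ref{upper}),
\[
1-O\Big(\gamma+\frac t\gamma+R^{-1/3}+\frac R{\sqrt m}\Big)-o(1)\le
(1-c_*+O(\gamma))\Big(1+O(\zeta)+2\sqrt{R\,\E\mathcal I}\Big).
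\]
Choose, in this order, $\gamma$ small, $R$ large, $m$ large, $y_0$ large and
$t_0$ small. Then $\E\mathcal I\ge c$.

For $\rho<\rho'$ we have $\E_\Gamma X\le0$, that is
$\E_\Gamma X_-\ge\E_\Gamma X_+$. If $X'$ is defined with $\Gamma'$, then
$\E\iint_{\rho<\rho'}X_+X'_-\ge(\E\mathcal I)^2$. As $|X|,|X'|\le R$, and
truncation is monotone and contracts differences, the first line of
(\ref{flip}) has probability at least $2g$ for some constant $g>0$. By
(\ref{tail}), the second line fails with probability less than $g$ if $R'$ is
a large enough constant. This proves (\ref{flip}). Note that $g$ and $R'$ do
not depend on $y\ge y_0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% Correlations between the fields
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
These reversals make the annealed signs strongly correlated. Write
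$P=P_\emptyset$, let $\Pi$ be the product of its marginals, and let $D$ denote
relative entropy. {\em For a large enough constant $y=y(K)$, all small $t$,
all $\epsilon$ and large $n$,}
\begin{equation}
\E\,D(P\|\Pi)\ge c\,\epsilon\lambda^2n-\ln2 .
\label{corr}
\end{equation}

Suppose that (\ref{flip}) holds. Take distinct variables
$x,x'_1,\dots,x'_{K-1}$ which occur in none of $\omega,\Gamma,\Gamma',A,B$.
With probability $1-o(1)$ there are at least $cn$ such variables. Form
$\omega^+$ by adding the three early clauses
\[
x\vee A,\qquad\bar x\vee B,\qquad j=x\vee x'_1\vee\dots\vee x'_{K-1},
\]
the last with mark at most $\epsilon$. Let $Z_0,Z_+,Z_-$ be the partition
functions of $\omega^+-j$ under $\Gamma$, $\Gamma\wedge x$ and
$\Gamma\wedge\bar x$, as functions of the signs other than $\xi_j$. With
$\kappa=2^{1-K}$, the partition function of $\omega^+$ under $\Gamma$
satisfies
\[
Z|_{\xi_j=\pm1}=(1-\kappa)Z_0+\kappa Z_\pm,\qquad
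\max(Z_+,Z_-)\le Z_0\le Z_++Z_- .
\]
The average of $Z_-^\lambda$ over the signs is
$e^{yV(\omega,\Gamma\wedge A)+O(\lambda)}$, and that of $Z_+^\lambda$ is
$e^{yV(\omega,\Gamma\wedge B)+O(\lambda)}$. We always have $Z\ge Z_+/2$, while
$Z\le4Z_-$ on the event $Z_->Z_0/4$. By (\ref{flip}) this event has
$P_\Gamma$--probability $O(e^{-yg})$. Outside it,
$Z|_{\xi_j=1}\ge(1+\kappa/2)Z|_{\xi_j=-1}$.

The conditional mean of $\xi_j$ given the other signs is
$\tanh[\frac\lambda2\ln(Z|_{\xi_j=1}/Z|_{\xi_j=-1})]$. It is at most $\lambda$
in absolute value, and at least $\kappa\lambda/5$ outside the above event. Fix
$y\ge y_0$ so large that the mean $\mu_j^\Gamma$ of $\xi_j$ under $P_\Gamma$
is at least $\kappa\lambda/10$. In the same way
$\mu_j^{\Gamma'}\le-\kappa\lambda/10$. Furthermore
$V(\omega^+,\emptyset)\le V(\omega,\emptyset)+O(t)$ and
$V(\omega^+,\Gamma)\ge V(\omega,\Gamma\wedge A)-O(t)$. For small $t$ the cost
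of $\Gamma$ in $\omega^+$, and likewise that of $\Gamma'$, is thus at most
$R'+1$.

Now return to an arbitrary triple $(\omega,\Gamma,\Gamma')$. Call it good if
$|\Gamma|$, $|\Gamma'|$, $u_\emptyset(\Gamma)$ and $u_\emptyset(\Gamma')$ are
at most $R'+1$. Extend $P_\Gamma$ and $P_{\Gamma'}$ to all of
$J(\omega,\emptyset)$ by keeping the missing signs at their original values.
For a good triple let $H$ count the $j$ with
$\mu_j^\Gamma-\mu_j^{\Gamma'}\ge\kappa\lambda/5$, and otherwise put $H=0$. In
$\omega^+$ the clause $j$ determines the other two added clauses, so Mecke's
formula applies without overcounting. For given $x$, the early clauses
$x\vee A$ have total intensity at least $1/2$, and so do the clauses
$\bar x\vee B$. The admissible clauses $j$ have total intensity at least
$c\epsilon n$. Hence $\E H\ge c\epsilon n$.

For a good triple, imposing $\Gamma$ lowers every $Z(\xi)$ and removes at most
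$|\Gamma|$ elements from $J$. Therefore $P\ge\vartheta P_\Gamma$ pointwise,
with the constant $\vartheta=(2e^y)^{-R'-1}$. Let $\Pi_\Gamma$ be the product
of the marginals of $P_\Gamma$ and $f=\ln(\Pi_\Gamma/\Pi)$, so that
$\E_\Pi e^{f_+}\le2$. The variational formula for relative entropy and
Pinsker's inequality give
\[
D(P\|\Pi)+\ln2\ge\E_Pf_+\ge\vartheta\,\E_{P_\Gamma}f
=\vartheta D(\Pi_\Gamma\|\Pi)\ge
\frac\vartheta2\sum_j(\mu_j^\Gamma-\mu_j)^2,
\]
where $\mu_j=\E_P\xi_j$. Averaging this with the same bound for $\Gamma'$
yields $D(P\|\Pi)+\ln2\ge c\lambda^2H$. For other triples this is trivial, and
(\ref{corr}) follows.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% The differential inequality and the singularity
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
It remains to convert (\ref{corr}) into entropy. Regard
\[
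\Psi(t,\lambda,\epsilon)=\frac{\E[V(\omega,\emptyset)-T_{\max}]}{nt}
=\frac1{n\lambda}\,\E\ln\Big[2^{-|J|}\sum_\xi
\Big(\sum_\sigma e^{(T(\sigma)-T_{\max})/t}\Big)^\lambda\Big]
\]
as a function of three independent parameters. Clearly $\partial_t\Psi\ge0$,
and $\Psi_0(t)=\Psi(t,\lambda,0)$ does not depend on $\lambda$. With $Q$ the
uniform law on signs, differentiation gives
\begin{align}
\lambda\,\partial_\lambda\Psi&=\frac{\E\,D(P\|Q)}{n\lambda}\ \ge\
\frac1{n\lambda}\,\E\Big[D(P\|\Pi)+\frac12\sum_{j\in J}\mu_j^2\Big],\\
\epsilon\,\partial_\epsilon\Psi&=-\frac1{2n\lambda}\,
\E\sum_{j\in J}\ln(1-\mu_j^2).
\end{align}
For the second identity, recall that pendant clauses belong to $J$
independently with probability $\epsilon$. Removing $j$ from $J$ changes $V/t$
by $\lambda^{-1}\ln(1\pm\mu_j)$ according to its original sign, which is
uniform and independent of $\mu_j$.

Since $|\mu_j|\le\lambda$ and $\E|J|=O(\epsilon n)$, we have
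$0\le\partial_\epsilon\Psi\le O(\lambda)$. In the difference of the two
derivatives the terms in $\mu_j^2$ cancel, leaving an error
$O(\epsilon\lambda^3)$. For $\lambda=yt$ and small $t$, (\ref{corr}) thus gives
\begin{equation}
\lambda\,\partial_\lambda\Psi-\epsilon\,\partial_\epsilon\Psi\ge
c\,\epsilon\lambda-\frac{\ln2}{n\lambda},\qquad
0\le\Psi-\Psi_0\le O(\epsilon\lambda).
\label{diff}
\end{equation}
Follow the path $\lambda=yt$, $\epsilon=\tau/t$ for $\tau\le t\le\Lambda\tau$.
On it $\epsilon\lambda=y\tau$ is constant, and by (\ref{diff}) $\Psi$
increases by at least $cy\tau\ln\Lambda-o(1)$. At both ends $\Psi$ is within
$O(y\tau)$ of $\Psi_0$, whatever the value of $\Lambda$. For a large constant
$\Lambda$ and all small $\tau$ we conclude that
\begin{equation}
\Psi_0(\Lambda\tau)-\Psi_0(\tau)\ge\tau-o(1).
\label{gain}
\end{equation}
No annealing is left in this inequality.

Introduce the nondecreasing function
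$\psi(t)=\sup_{\alpha\le\alpha_c}[S(\alpha)-(\alpha_c-\alpha)/t]$. As
$0\le S\le\ln2$, for small $t$ the supremum is attained within $t\ln2$ of
$\alpha_c$. If $N/n\to\nu$ and $1<\theta<\alpha_c\nu^{1-K}$, the number of
assignments with $T(\sigma)\ge\theta n$ is
$\exp[\nu nS(\theta\nu^{K-1})+o(n)]$ with probability tending to one. Divide
the range of lifetimes into short intervals and use (\ref{tmax}). For small
$t$ this shows that $n^{-1}\ln\sum_\sigma e^{(T(\sigma)-T_{\max})/t}$, which
lies in $[0,2\ln2]$, converges in probability to $\nu\psi(t\nu^K)$. Hence
$\Psi_0(t)$ tends to the average of $\nu\psi(t\nu^K)$ over
$\nu\in[1,1+\gamma]$. As $1\le\nu^K\le2$, (\ref{gain}) implies
\begin{equation}
\psi(2\Lambda\tau)-\psi(\tau)\ge\tau/2 .
\label{psi}
\end{equation}

Let $\alpha_\tau$ attain $\psi(2\Lambda\tau)$. Using it as a trial point for
$\psi(\tau)$ bounds the left side of (\ref{psi}) by
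$(\alpha_c-\alpha_\tau)/\tau$. Therefore $\alpha_\tau\le\alpha_c-\tau^2/2$.
Maximality gives $|S'(\alpha_\tau)|\ge1/(2\Lambda\tau)$, and
$\alpha_\tau\to\alpha_c$ as $\tau\to0$. By (\ref{mono}),
$|S'(\alpha_c-\tau^2/2)|\ge1/(4\Lambda\tau)$ for all small $\tau$. In other
words,
\begin{equation}
|S'(\alpha)|\ge\frac c{\sqrt{\alpha_c-\alpha}}
\label{slope}
\end{equation}
near $\alpha_c$. Each new clause multiplies $\NN$ by $1-2^{-K}$ on average, so
Markov's inequality gives $|S'|\ge2^{-K}$ everywhere. After reducing $c$,
(\ref{slope}) thus holds on all of $(0,\alpha_c)$. Integrating it proves
(\ref{main}).

\medskip
In conclusion, for every $K\ge3$ exponentially many solutions survive up to
the threshold, as found in \cite{MZ}, but the rate at which clauses remove
them diverges there. No expression with a finite slope at $\alpha_c$, and in
particular no power series converging beyond $\alpha_c$, can equal the entropy
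near the transition. The proof makes no assumption on the organization of the
solutions. It gives only one side of the predicted law: we have not shown that
$S(\alpha)-S(\alpha_c)=O(\sqrt{\alpha_c-\alpha})$, nor computed $S(\alpha_c)$,
and our constant $c$ is very small. A matching upper bound would presumably
require a strict stability property of the survey propagation solution that
determines the threshold \cite{AV}.

\begin{thebibliography}{99}
\bibitem{MZ} R. Monasson and R. Zecchina, Phys. Rev. Lett. {\bf 76}, 3881
(1996), arXiv:cond-mat/9603014; see also Phys. Rev. E {\bf 56}, 1357 (1997).

\bibitem{BD} Y. Boufkhad and O. Dubois, Theor. Comput. Sci. {\bf 215}, 1
(1999).

\bibitem{twosat} D. Achlioptas, A. Coja-Oghlan, M. Hahn-Klimroth, J. Lee,
N. M\"uller, M. Penschuck and G. Zhou, Random Struct. Alg. {\bf 58}, 609
(2021), arXiv:2002.03690.

\bibitem{DSS} J. Ding, A. Sly and N. Sun, Ann. Math. {\bf 196}, 1 (2022).

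\bibitem{Car} G. Carenini, {\it A polynomial scaling window for random
$k$-SAT and a proof of the satisfiability conjecture}, ECCC Report TR26-229
(2026).

\bibitem{OAI} OpenAI, {\it A limiting satisfiability threshold for every fixed
clause size}, github.com/openai/math (2026); exposition by D. Gamarnik,
arXiv:2611.10139. The last satisfiable index, capped at $2^{K+1}N$, has
variance $O(N^{1+2/K})$. The stated rate follows from Chebyshev's inequality.

\bibitem{AV} D. Achlioptas and F. Vorobyev, {\it The random $k$-SAT
threshold}, arXiv:2612.21251. The variable $\alpha^{-1/(K-1)}$ and the
exponent $K/(K-1)$ also appear in their variational formula.

\bibitem{low} A. Montanari and D. Shah, Proc. SODA (2007); A. Chatterjee,
A. Coja-Oghlan, C. Greenhill, V. Pfenninger, M. Rolvien, P. Zakharov and
K. Zampetakis, arXiv:2506.01359.

\bibitem{cond} {\it Condensation and counting in random $k$-SAT},
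arXiv:2612.43793.

\bibitem{Pan} D. Panchenko, arXiv:2610.39545 and arXiv:2611.35973. For even
$K$ see also OpenAI, {\it The M\'ezard--Parisi formula for diluted spin
glasses}, github.com/openai/math (2026).

\bibitem{cavity} F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian
and L. Zdeborov\'a, Proc. Natl. Acad. Sci. USA {\bf 104}, 10318 (2007);
A. Montanari, F. Ricci-Tersenghi and G. Semerjian, J. Stat. Mech. P04004
(2008), arXiv:0802.3627.

\bibitem{SSZ} A. Sly, N. Sun and Y. Zhang, Probab. Theory Relat. Fields
{\bf 182}, 1 (2022).

\bibitem{AM} E. Abbe and A. Montanari, Random Struct. Alg. {\bf 45}, 362
(2014); Theorem 1 of arXiv:1006.3786.

\bibitem{bounds} The bound $2^K\ln2$ is the first moment bound, and $\alpha_c$
is nondecreasing in $K$. For $3.003\le\alpha_c(3)\le4.4898$ see A. Frieze and
S. Suen, J. Algorithms {\bf 20}, 312 (1996), and J. D\'{\i}az, L. Kirousis,
D. Mitsche and X. P\'erez-Gim\'enez, Theor. Comput. Sci. {\bf 410}, 2920
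(2009).

\bibitem{interp} F. Guerra and F. L. Toninelli, Commun. Math. Phys. {\bf 230},
71 (2002); S. Franz and M. Leone, J. Stat. Phys. {\bf 111}, 535 (2003);
D. Panchenko and M. Talagrand, Probab. Theory Relat. Fields {\bf 130}, 319
(2004). The RS bound is proved in the last two at positive temperature. It
passes to zero temperature by monotone convergence.

\bibitem{anneal} R. W. Penney, A. C. C. Coolen and D. Sherrington, J. Phys. A
{\bf 26}, 3681 (1993); V. Dotsenko, S. Franz and M. M\'ezard, J. Phys. A
{\bf 27}, 2351 (1994).

\bibitem{AG} M. Aizenman and G. Grimmett, J. Stat. Phys. {\bf 63}, 817 (1991).

\bibitem{LP} For a Poisson process $\omega$ of intensity $de$,
$\E\sum_{e\in\omega}F(e,\omega)=\int\E F(e,\omega+e)\,de$, and likewise for
tuples of distinct points. See G. Last and M. Penrose, {\it Lectures on the
Poisson Process} (Cambridge University Press, 2017), Chapter 4.

\bibitem{Fri} E. Friedgut, J. Amer. Math. Soc. {\bf 12}, 1017 (1999).

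\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, Phys. Rev. B {\bf 68},
214403 (2003). Splitting the clauses at a variable by sign is also used in the
deletion estimate of OpenAI, {\it Computing the random 3-SAT threshold},
github.com/openai/math (2026).

\bibitem{KPB} S. Karlin, F. Proschan and R. E. Barlow, Pacific J. Math.
{\bf 11}, 1023 (1961); C. Borell, Math. Ann. {\bf 205}, 323 (1973).
\end{thebibliography}
\end{document}
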